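# Optimal Contention Resolution for Hypergraph Matchings, and the Füredi–Kahn–Seymour Conjecture for Large Edges

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how well the interim relaxation can be rounded when every agent needs a bundle of at most $k$ resources. Let $\rho=k-1+1/k$. For every $k\ge7$ we give an explicit contention resolution scheme (CRS) for hypergraph matchings with selectability $(1-e^{-\rho})/\rho$. Whenever a projective plane of order $k-1$ exists, no scheme does better, even one that sees all active edges in advance. Our scheme is greedy in a biased random order. It therefore yields sequential, dominant-strategy mechanisms whose worst-case ratio to the relaxation equals that of the optimal Bayesian mechanism. We then extend the method so that each sufficiently large edge receives the guarantee for its own size. This proves the 1993 conjecture of Füredi, Kahn and Seymour for all h\text{}ypergraphs whose edges have size at least an absolute constant.

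## 1 Introduction

A standard way to design a Bayesian mechanism is to require feasibility only in expectation, solve the resulting linear program, and round. Alaei [Ala14] developed this approach for supply constraints. Bhawalkar, Mertzanidis, Mohan and Psomas [BMMP24] extended it to downward-closed constraints by rounding an interim relaxation with a contention resolution scheme [CVZ14]. The fraction of revenue retained is the selectability of the scheme, so the central quantitative question is what selectability is possible.

For one matroid the answer is $1-1/e$ [CVZ14]. Much less is known when an agent takes part in several constraints. The basic case is hypergraph matching: each agent needs at most $k$ resources, and each resource can be used once. Composing one scheme per constraint, as [BMMP24] do for rows and columns, is lossy. A direct analysis of random greedy gives $(1-e^{-k})/k$ [BSSX20], and Ma, MacRury and Zhang [MMZ24] show that this baseline can be beaten. To our knowledge, the optimal selectability was not known for any $k\ge3$.

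A classical question lies behind this one. Write
$$\rho(k)=k-1+\frac1k .$$
Füredi, Kahn and Seymour [FKS93] proved that the matching LP of a $k$-uniform hypergraph has integrality gap at most $\rho(k)$. They conjectured that the bound holds edge by edge: every fractional matching $x$ can be rounded to a random matching that contains each edge $e$ with probability at least $x_e/\rho(|e|)$.

The usual proofs of the uniform theorem first move to an extreme point of the LP [CL12]. A CRS cannot do this, because it may use only the edges that happen to be active.

### 1.1 Our Contributions

We replace the extreme-point argument by a local counting inequality that holds for every fractional matching.

**An optimal scheme.** For every $k\ge7$ we give a polynomial-time CRS with selectability
$$c_k=\frac{1-e^{-\rho(k)}}{\rho(k)}$$
(Theorem 2). This is exactly optimal when a projective plane of order $k-1$ exists, and in particular when $k-1$ is a prime power (Proposition 1). For $k=8$ the optimum is about $0.1402$, against a baseline of $0.1250$.

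Edges with heavier neighborhoods tend to come slightly earlier in our order. The analysis rests on a dichotomy for the neighbors of an edge $f$. If they seldom meet edges outside the neighborhood of $f$, then they must often overlap one another in several vertices. Their own neighborhoods are then light, so they come late enough. If they often meet outside edges, then those edges often block them before they can block $f$.

**Applications.** For agents with public bundles and multi-parameter types, we obtain sequential, dominant-strategy mechanisms that earn a $c_k$ fraction of the interim relaxation. When the plane exists, no Bayesian mechanism guarantees a larger fraction (Application 1).

**Extensions.** There is an absolute constant $k_0$ such that one scheme gives every edge $e$ with $|e|\ge k_0$ selectability $c_{|e|}$, whatever the sizes of the other edges (Theorem 3). The same theorem proves the Füredi–Kahn–Seymour conjecture for hypergraphs whose edges all have size at least $k_0$ (Corollary 1).

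We do not determine the optimal selectability for $2\le k\le6$, and we do not settle the conjecture for small edges. We have not computed $k_0$. Theorem 3, unlike Theorem 2, is an existence result.

**Roadmap.** Section 2 defines the model and the greedy process. Section 3 turns schemes into mechanisms. Section 4 constructs the optimal scheme, and Section 5 applies it. Section 6 treats edges of different sizes. Appendix A discusses further related work.

## 2 Preliminaries

### 2.1 Mechanism Design Preliminaries

A seller has one unit of each resource in a finite set $V$. Agent $i$ has a public nonempty bundle $e_i\subseteq V$ and can receive at most one of finitely many service options. Every option consumes $e_i$. The agent's vector $v_i$ of option values is private and is drawn from a known distribution with finite support. Agents are independent and quasi-linear. The values of one agent may be arbitrarily correlated. An agent with a single option is *single-minded*.

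The interim relaxation has variables $\pi_{ij}(v_i)\ge0$ for allocation probabilities and $q_i(v_i)$ for payments:
$$
\begin{aligned}
\max\quad&\sum_i\mathbb E[q_i(v_i)]\\
\text{s.t.}\quad&v_i\cdot\pi_i(v_i)-q_i(v_i)\ge\max\{0,\ v_i\cdot\pi_i(v_i')-q_i(v_i')\}&&\forall i,v_i,v_i',\\
&\textstyle\sum_j\pi_{ij}(v_i)\le1&&\forall i,v_i,\\
&\textstyle\sum_{i:\,p\in e_i}\mathbb E\big[\sum_j\pi_{ij}(v_i)\big]\le1&&\forall p\in V.
\end{aligned}
$$
Its value, denoted $\mathrm{LP}$, bounds the revenue of every Bayesian incentive compatible and individually rational (BIC-IR) mechanism.

### 2.2 CRS Preliminaries

Hypergraphs $(V,E)$ are finite, with nonempty and possibly repeated edges. A *fractional matching* is a vector $x\ge0$ whose *load* $\sum_{e\ni p}x_e$ is at most $1$ at every vertex $p$. We discard edges with $x_e=0$. All our bounds refer to this standard LP, which contains the convex hull of the matchings.

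**Definition 1 (CRS).** Each edge $e$ is *active* independently with probability $x_e$. A CRS selects a matching $M$ of active edges. It is *$c$-selectable* if $\Pr[e\in M]\ge c\,x_e$ for every $e$.

**Definition 2 (Ordered CRS).** An ordered CRS draws an order of the edges independently of the active set. At the turn of $e$, it declares $e$ open or closed before learning whether $e$ is active. It selects $e$ exactly when $e$ is open and active.

Let $N(f)$ be the set of edges meeting $f$, including $f$ itself. Write $x(S)=\sum_{e\in S}x_e$, and put
$$n_f=x(N(f)),\qquad X_f=|f|-n_f,\qquad o_{g,f}=x\big(N(g)\setminus N(f)\big).$$

**Saturation.** Given $k$, we may assume that all edges have size at least $k$ and all loads equal $1$. First pad smaller edges with private vertices to size $k$. Then take $k$ disjoint copies of the hypergraph. For each vertex, add an edge consisting of its $k$ copies, with $x$-value equal to the missing load. A scheme for the larger instance gives one for the original by simulating the extra edges.

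From now on all loads equal $1$. Consequently,
$$\sum_{g\in N(f)}x_g|g\cap f|=|f|,\qquad X_f=\sum_g x_g\,(|g\cap f|-1)^+.\tag{1}$$

### 2.3 Poisson Greedy Preliminaries

Give each edge a rate $a_e\ge0$ and a deadline $T_e$. Edge $e$ *rings* according to an independent Poisson process of intensity $a_ex_e$ on $[0,T_e]$. An edge is *free* if it meets no edge selected so far. The *greedy process* selects an edge whenever it rings while free. Thus
$$\Pr[f\in M]=a_fx_f\int_0^{T_f}\Pr[f\text{ is free at time }s]\,ds.\tag{2}$$

If $a_e>0$ and $a_eT_e\le1$ for all $e$, the following ordered CRS simulates this process.

> **Algorithm 1.**
> 1. Draw independent uniform $t_e\in[0,1]$, and set $s_e=t_e/a_e$.
> 2. If $s_e\le T_e$, mark $e$ with probability $\exp(-x_et_e)$.
> 3. Visit the edges in increasing order of $s_e$. Declare an edge open if it is marked and free.

Indeed, only the first ring of an edge can lead to its selection. That ring has density $a_ex_e\exp(-a_ex_es)$ on $[0,T_e]$. This is also the density of $s_e$ on the event that $e$ is marked and active.

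For $g\in N(f)$, let $b_{g,f}(s)$ be the probability that $g$ is not free at time $s$ when the process is run on $E\setminus N(f)$ only. This probability is nondecreasing in $s$.

**Lemma 1.** For every edge $f$ and time $s$,
$$\Pr[f\text{ is free at time }s]\ge\exp\Big(-\sum_{g\in N(f)}a_gx_g\int_0^s\big(1-b_{g,f}(u)\big)\,du\Big).$$

*Proof.* The full run and the run on $E\setminus N(f)$ agree until an edge of $N(f)$ is selected. So $f$ is free at time $s$ exactly when no $g\in N(f)$ has rung while free in the restricted run. Let $F_g$ be the length of time in $[0,s]$ during which $g$ is free in that run. Conditional on the restricted run, the event has probability at least $\exp(-\sum_g a_gx_gF_g)$. Jensen's inequality gives the claim. ∎

## 3 Mechanisms from Ordered CRSs

The following reduction is standard [CHMS10, Yan11, Ala14].

**Theorem 1.** Suppose every fractional matching on the bundles has a $c$-selectable ordered CRS. Then a sequential mechanism earns at least $c\cdot\mathrm{LP}$. Truthful reporting is a dominant strategy and is individually rational, in expectation over the agent's own lottery.

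*Proof.* Take an optimal solution $(\pi,q)$ and put $x_i=\mathbb E[\sum_j\pi_{ij}(v_i)]$. We have $\mathbb E[q_i]\ge0$, since otherwise setting agent $i$'s variables to zero would improve the solution. If $x_i=0$, individual rationality forces $\mathbb E[q_i]=0$, and we ignore the agent.

Run the scheme for $x$. An open agent reports $v_i$, pays $q_i(v_i)$, and receives the lottery $\pi_i(v_i)$. She counts as active if the lottery serves her. A closed agent receives and pays nothing, and her activity is simulated by an independent coin.

Whether an agent is open does not depend on her report, so the first LP constraint gives the incentive properties. Under truthful reporting, agents are independently active with probabilities $x_i$. Each is therefore open with probability at least $c$, independently of her type. The revenue is at least $c\sum_i\mathbb E[q_i]$. ∎

## 4 Constructing an Optimal CRS

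**Theorem 2.** Let $k\ge7$. Every fractional matching in a hypergraph with edges of size at most $k$ has a polynomial-time, $c_k$-selectable ordered CRS.

**Proposition 1.** If a projective plane of order $k-1$ exists, no CRS guarantees selectability greater than $c_k$ on all $k$-uniform hypergraphs.

*Proof.* The plane has $k^2-k+1$ lines, with $k$ points on each line and $k$ lines through each point. Take $L$ copies of every line, each with $x$-value $1/(kL)$. The total mass is $\rho(k)$, and any two edges meet. A $c$-selectable scheme therefore satisfies $c\,\rho(k)\le\Pr[\text{some edge is active}]$. The right side tends to $1-e^{-\rho(k)}$ as $L\to\infty$. ∎

### 4.1 A Local Counting Inequality

Consider the edges that pass through a vertex $q\notin f$ and meet $f$. They have only $|f|$ vertices at which to meet it, so many pairs of them share a second vertex. The next lemma quantifies this. It allows unequal edge sizes, for use in Section 6.

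Fix an edge $f$ of size $k\ge2$ and a family $K\subseteq N(f)$. For $q\notin f$, let $d_q=\sum_{h\in K:\,q\in h}x_h$. For $g\in K$, define
$$j_g=|g\cap f|,\qquad D_g=\sum_{q\in g\setminus f}d_q,\qquad U_g=\sum_{h\notin K}x_h|g\cap h|,\qquad \tilde o_g=x(N(g)\setminus K).$$
Then $U_g\ge\tilde o_g$ and $|g|-j_g-U_g\le D_g\le|g|-j_g$. If $K=N(f)$, then $\tilde o_g=o_{g,f}$ and $D_g=|g|-j_g-U_g$. Finally, let
$$r_g=1+\frac{j_g-1}{k+\sqrt{kj_g}}\in\Big[1,\frac32\Big].$$

**Lemma 2.** There are numbers $B_g\ge0$, for $g\in K$, such that
$$\sum_{g\in K}x_gB_g\le\frac{k-1}{k^2}+\frac1k\sum_{g\in K}x_gD_g\tag{3}$$
and, for every $z\ge0$,
$$B_g\ge\frac{2z}{k}\Big(k-1-r_g(k-j_g-D_g)\Big)-z^2\big(X_g-U_g+\tilde o_g\big).\tag{4}$$

*Proof.* Let $\sigma(p,q)$ be the total $x$-value of the edges of $K$ containing both $p$ and $q$. Set $t_q=d_q/k$ for $q\notin f$, and $t_q=k^{-3/2}$ for $q\in f$. Define
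$$B_g=\sum_{p\in g\cap f}\ \sum_{q\in g\setminus\{p\}}\frac{t_q^2}{\sigma(p,q)}.$$
The denominators are at least $x_g>0$. Exchanging the order of summation gives
$$\sum_{g\in K}x_gB_g\le\sum_{p\in f}\sum_{q\ne p}t_q^2=\frac{k-1}{k^2}+\frac1k\sum_{q\notin f}d_q^2.$$
Since $\sum_{q\notin f}d_q^2=\sum_{g\in K}x_gD_g$, this proves (3).

Fix $g$, and write $j=j_g$ and $r=r_g$. For every $p\in g$, equation (1) gives
$$\sum_{q\in g\setminus\{p\}}\sigma(p,q)\le\sum_{h\in K}x_h(|g\cap h|-1)^+=X_g-U_g+\tilde o_g.$$
Apply $t^2/\sigma\ge2zt/\sqrt j-z^2\sigma/j$ to each term of $B_g$. We obtain
$$B_g\ge\frac{2z}{k}\Big(\sqrt j\,D_g+(j-1)\sqrt{j/k}\Big)-z^2(X_g-U_g+\tilde o_g).$$
The definition of $r$ gives $r\le\sqrt j$ and $(j-1)\sqrt{j/k}=k-1-r(k-j)$. Substituting proves (4). ∎

### 4.2 Choosing the Rates

For the rest of this section, saturation lets us assume that every edge has size exactly $k$. Write $\rho=\rho(k)$ and $\omega=1-1/k$. We run Algorithm 1 with
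$$a_g=\max\Big\{\frac{n_g-1/k}{k-1},\ 1-\frac1k\Big\},\qquad T_g=\frac1{a_g}.$$
Equivalently,
$$a_g=1+\frac{\omega-\min\{X_g,2\omega\}}{k-1}\in\Big[1-\frac1k,\ 1+\frac1k\Big].\tag{5}$$

**Lemma 3.** For every edge $f$,
$$\sum_{g\in N(f)}x_ga_g\le\rho\,a_f+\sum_{g\in N(f)}x_g\ell_g,\qquad\text{where }\ \ell_g=\frac{(2r_g-1)\,o_{g,f}}{k(k-1)}.$$

*Proof.* Apply Lemma 2 with $K=N(f)$ and $z=1$, and abbreviate $o_g=o_{g,f}$. Inequality (4) reads
$$X_g\ge2\omega-B_g-\frac{2r_gU_g}{k}+(U_g-o_g).$$
Since $U_g\ge o_g$ and $2r_g-1\le k$, it follows that
$$\min\{X_g,2\omega\}\ge2\omega-B_g-\frac{U_g}{k}-\frac{(2r_g-1)o_g}{k}.\tag{6}$$
Taking the minimum is harmless because the right side is at most $2\omega$.

By (3) and (1),
$$\sum_g x_g\Big(B_g+\frac{U_g}{k}\Big)\le\frac{k-1}{k^2}+\frac1k\sum_gx_g(k-j_g)=n_f-\frac\rho k.\tag{7}$$
Combining (5), (6) and (7) gives
$$\sum_gx_g(a_g-\ell_g)\le n_f+\frac{n_f-\rho}{k(k-1)}=\rho\,\frac{n_f-1/k}{k-1}\le\rho\,a_f.\qquad∎$$

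The error $\ell_g$ is proportional to the mass of the neighbors of $g$ outside $N(f)$. We now show that these neighbors block $g$ often enough to pay for it.

**Lemma 4.** If $k\ge7$ and $g\in N(f)$, then
$$\int_0^1\big(a_g\,b_{g,f}(u/a_f)-\ell_g\big)\big(e^{-\rho u}-e^{-\rho}\big)\,du\ge0.$$

*Proof.* Let $O=N(g)\setminus N(f)$, $o=x(O)$ and $j=|g\cap f|$. Then $o\le k-j$. Every clock runs at least until time $k/(k+1)$.

In the run on $E\setminus N(f)$, suppose the first ring in $O$ belongs to $h$. If no edge of $N(h)\setminus N(g)$ has rung earlier, then $h$ is selected and blocks $g$. The total intensity of $O$ is at least $o(k-1)/k$. Since $h$ shares a vertex with $g$, we have $x(N(h)\setminus N(g))\le k-1$. That set therefore has intensity at most $(k-1)(k+1)/k$.

Put $\lambda=o(k-1)/(k+1)$ and $\mu=\lambda+k-1$. Comparing exponential clocks gives, for $0\le u\le1$,
$$b_{g,f}(u/a_f)\ge b_{g,f}\Big(\frac{uk}{k+1}\Big)\ge\frac\lambda\mu\big(1-e^{-\mu u}\big)=:\underline b(u).$$
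We have $\rho\int_0^\infty\underline b(u)e^{-\rho u}du=\lambda/(\rho+\mu)$ and $\underline b\le\lambda/\mu$. Hence
$$\rho\int_0^1\underline b(u)\big(e^{-\rho u}-e^{-\rho}\big)du\ge\frac{\lambda}{\rho+\mu}-\frac\lambda\mu(\rho+1)e^{-\rho}\ge\frac{0.96\,\lambda}{\rho+\mu}.$$
The last step uses $1+\rho/\mu\le2.03$ and $(\rho+1)e^{-\rho}\le7e^{-6}<0.018$.

Also $\rho\int_0^1(e^{-\rho u}-e^{-\rho})du\le1$ and $a_g\ge(k-1)/k$. It therefore suffices to prove
$$0.96\,\frac{(k-1)^3}{k+1}\ge(2r_g-1)(\rho+\mu).\tag{8}$$
Using $\sqrt{kj}\ge j$ and $\lambda\le k-j$, we get
$$(2r_g-1)(\rho+\mu)\le\frac{(k+3j-2)(3k-j-1)}{k+j}\le\frac{17}4(k-1).$$
The second inequality is equivalent to
$$12j^2-(15k+13)j+5k^2+11k-8\ge0,$$
which holds because the discriminant $-15k^2-138k+553$ is negative. Finally, $0.96\,(k-1)^2/(k+1)\ge4.32>17/4$ for $k\ge7$. This proves (8). ∎

*Proof of Theorem 2.* Substitute $s=t/a_f$ in (2), and apply Lemmas 1 and 3:
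$$\frac{\Pr[f\in M]}{x_f}\ge\int_0^1e^{-\rho t}\exp\Big(\frac1{a_f}\sum_{g\in N(f)}x_g\int_0^t\big(a_gb_{g,f}(u/a_f)-\ell_g\big)du\Big)dt.$$
Use $e^y\ge1+y$ and exchange the integrals. The right side is at least
$$\frac{1-e^{-\rho}}\rho+\frac1{\rho a_f}\sum_{g\in N(f)}x_g\int_0^1\big(a_gb_{g,f}(u/a_f)-\ell_g\big)\big(e^{-\rho u}-e^{-\rho}\big)du.$$
Every summand is nonnegative by Lemma 4. The saturated instance and its rates are computable in polynomial time. ∎

## 5 Applications

**Application 1 (Theorems 1 and 2).** Suppose every bundle has at most $k\ge7$ resources. There is an efficiently computable sequential mechanism, with the incentive properties of Theorem 1, that earns at least $c_k\cdot\mathrm{LP}$. If a projective plane of order $k-1$ exists, BIC-IR mechanisms cannot guarantee a larger fraction of $\mathrm{LP}$, even for single-minded agents.

*Proof.* Only the upper bound remains. Place $L$ single-minded agents on each line of the plane. Each has value $1$ with probability $1/(kL)$ and value $0$ otherwise. Offering every agent the price $1$ is feasible for the relaxation, so $\mathrm{LP}\ge\rho(k)$.

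A mechanism can serve at most one agent. By individual rationality, its revenue is at most the probability that some agent has value $1$. This probability tends to $1-e^{-\rho(k)}$ as $L\to\infty$. ∎

For these $k$, the worst-case gap between the interim relaxation and the optimal revenue is therefore exactly $\rho(k)/(1-e^{-\rho(k)})$. Requiring a sequential, dominant-strategy mechanism does not increase it.

## 6 Extensions to Non-Uniform Hypergraphs

**Theorem 3.** There is an absolute constant $k_0$ with the following property. Let $x$ be a fractional matching in any hypergraph, and put $\rho_f=\rho(\max\{|f|,k_0\})$. For every $T\ge1$, there is a random matching $M$ with
$$\Pr[f\in M]=x_f\,\frac{1-e^{-T\rho_f}}{\rho_f}\qquad\text{for every edge }f.$$
For $T=1$, it is produced by an ordered CRS.

**Corollary 1.** For every fractional matching $x$, some random matching contains each edge $e$ with probability $x_e/\rho(|e|)$ if $|e|\ge k_0$, and with probability $x_e/|e|$ otherwise. In particular, if all edges have size at least $k_0$, then for all weights $w\ge0$ there is a matching $M$ with
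$$\sum_{e\in M}\Big(|e|-1+\frac1{|e|}\Big)w_e\ \ge\ \sum_ew_ex_e.$$

*Proof.* Apply Theorem 3 to the edges of size at least $k_0$, and let $T\to\infty$. The convex hull of the matchings is closed, so the limiting probabilities are attained.

Insert the remaining edges in nonincreasing order of size. When $e$ is reached, every earlier edge $g$ has probability at most $x_g/|e|$. So $e$ is blocked with probability at most $(n_e-x_e)/|e|\le1-x_e/|e|$. It can therefore be added with total probability $x_e/|e|$. The last statement follows by taking expectations. ∎

The new difficulty is that the outside neighbors of $g$ may be very large edges, which are blocked too quickly to block $g$. In that case, however, $g$ has more selection probability than it needs, and we can lower its rate. We make these adjustments simultaneously through a fixed point.

By saturation, assume all sizes $k_g=|g|$ are at least $k_0$. Below, $C$ denotes an absolute constant that may change between lines. No constant depends on $T$ or $k_0$, and we choose $k_0$ last.

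### 6.1 Upper Bounds on the Rates

Let $\omega_g=1-1/k_g$. For an absolute constant $\Lambda$ fixed in the proof of Lemma 5, define
$$Q_g=\max\Big\{0,\ \max_{3/4\le z\le5/4}\big(2z\omega_g-z^2X_g\big)\Big\},$$
$$\psi_g=1+\frac{Q_g-\omega_g}{k_g-1},\qquad\varphi_g=\Big(1-\frac\Lambda{k_g}\Big)\psi_g,\qquad R_g=\frac{Q_g-2\omega_g+X_g}{2}.$$
We have $0\le Q_g\le5/2$. Hence $\psi_g,\varphi_g\in[1/2,2]$ and $R_g\le k_g$ when $k_0$ is large. Taking $z=1$, $3/4$ and $5/4$ in turn shows that
$$R_g\ge0,\qquad R_g\ge\frac{X_g}{40}\ \text{ if }X_g\ge1.3,\qquad R_g\ge\frac1{20}\ \text{ if }X_g\le0.7.\tag{9}$$

**Lemma 5.** Let $f$ have size $k$, and put $\theta_{g,f}=\min\{k,\ o_{g,f}+(k_g-k)^+\}$. Then
$$\sum_{g\in N(f)}x_g\varphi_g\le\rho_f\varphi_f-R_f+\frac C{k^2}\sum_{g\in N(f)}x_g\theta_{g,f}.$$

*Proof.* Write $\rho=\rho_f$, $\omega=\omega_f$ and $\delta_g=|1/k_g-1/k|$. Apply Lemma 2 to $K=\{g\in N(f):k_g\le2k\}$, and set $B_g=\tilde o_g=0$ for $g\in N(f)\setminus K$. Note that
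$$|k_g-k|\le2k^2\delta_g\ \text{ for }g\in K,\qquad\delta_g\ge\frac1{2k}\ \text{ for }g\in N(f)\setminus K.\tag{10}$$

Let $g\in K$. We have $k-j_g-D_g\le U_g+|k_g-k|$ and $r_g\le3/2$. For $z\in[3/4,5/4]$, inequality (4) therefore gives
$$B_g\ge2z\omega-z^2X_g+\Big(z^2-\frac{3z}k\Big)(U_g-\tilde o_g)-\frac{3z}k\big(\tilde o_g+|k_g-k|\big).$$
The term containing $U_g-\tilde o_g$ is nonnegative. Since $|\omega_g-\omega|=\delta_g$ and $B_g\ge0$, we obtain $Q_g\le B_g+C(\tilde o_g/k+k\delta_g)$. As $Q_g-\omega_g$ is bounded, replacing $k_g-1$ by $k-1$ in $\psi_g$ costs at most $C\delta_g$. Thus
$$\psi_g\le1+\frac{B_g-\omega}{k-1}+C\Big(\frac{\tilde o_g}{k^2}+\delta_g\Big).\tag{11}$$
This also holds for $g\in N(f)\setminus K$, by (10) and the bound $\psi_g\le1+1/k$.

To sum (11) we use two estimates. First, (3), (1) and (10) give, as in (7),
$$\sum_gx_gB_g\le n_f-\frac\rho k+2k\sum_gx_g\delta_g.$$
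Second, for $g\in K$ we have $o_{g,f}\le2k$, so
$$\tilde o_g\le o_{g,f}+x(N(f)\setminus K)\le2\min\{k,o_{g,f}\}+2k\sum_{h\in N(f)}x_h\delta_h.$$
Since $n_f\le k$, there is an absolute constant $C_1$, independent of $\Lambda$, such that
$$\sum_{g\in N(f)}x_g\psi_g\le\rho\,\frac{n_f-1/k}{k-1}+C_1\sum_{g\in N(f)}x_g\Big(\delta_g+\frac{\min\{k,o_{g,f}\}}{k^2}\Big).\tag{12}$$

Set $\Lambda=2C_1$ and $A=1-\Lambda/k\in[1/2,1]$. Multiply (12) by $A$, and compare $A\psi_g$ with $\varphi_g$.

- If $k_g\le k$, then $\varphi_g=A\psi_g-\Lambda\delta_g\psi_g\le A\psi_g-C_1\delta_g$. This cancels the error $\delta_g$ in (12).
- If $k_g>k$, then $\varphi_g\le A\psi_g+2\Lambda\delta_g$, and $\delta_g\le\theta_{g,f}/k^2$.

The lemma now follows from
$$\rho\varphi_f-A\rho\,\frac{n_f-1/k}{k-1}=\frac{2A\rho}{k-1}R_f\ge R_f.\qquad∎$$

### 6.2 Proof of Theorem 3

**The fixed point.** Put $\gamma_f=(1-e^{-T\rho_f})/\rho_f$, and give edge $f$ the deadline $T_f=T/\varphi_f\ge1/2$. For rates $a\in\prod_f[0,\varphi_f]$, let
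$$I_f(a)=\int_0^{T_f}\Pr[f\text{ is free at time }s]\,ds.$$
This function is positive and continuous. By Brouwer's theorem there are rates satisfying
$$a_f=\min\{\varphi_f,\ \gamma_f/I_f(a)\}\qquad\text{for all }f.\tag{13}$$
Fix these rates, and define the surplus
$$Z_f=k_f\Big(\frac{\varphi_fI_f}{\gamma_f}-1\Big).$$
It suffices to prove that $Z_f\ge0$ for all $f$. Then (13) gives $a_fI_f=\gamma_f$, and (2) gives the stated probabilities. For $T=1$ we have $a_fT_f\le1$, so Algorithm 1 applies.

**A lower bound on the surplus.** For $g\in N(f)$, write
$$\bar b_{g,f}=b_{g,f}(1/k_f),\qquad y_{g,f}=(\varphi_g-a_g)+a_g\bar b_{g,f},\qquad\Gamma_f=R_f+\sum_{g\in N(f)}x_gy_{g,f}.$$
The quantity $y_{g,f}$ measures how much $f$ gains because $g$ is slowed down or blocked. Note that $y_{g,f}\ge\bar b_{g,f}/2$ and $0\le\Gamma_f\le3k_f$.

Fix $f$ of size $k$. Let $H=\sum_{g\in N(f)}a_gx_g\le2k$ and $G=\sum_{g\in N(f)}a_gx_g\bar b_{g,f}$. By Lemma 1, $f$ is free at time $s$ with probability at least $e^{-Hs}\big(1+(s-1/k)^+G\big)$. Integrating the second term over $[1/k,2/k]$ only gives
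$$\varphi_fI_f\ge\int_0^Te^{-tH/\varphi_f}dt+\frac{e^{-4}G}{4k^2}.$$
By convexity, the integral is at least $\gamma_f\big(1+\kappa(\rho_f-H/\varphi_f)\big)$, where
$$\kappa=\frac1{\rho_f}-\frac{T}{e^{T\rho_f}-1}\in\Big[\frac1{2k},\frac2k\Big].$$
Now use $\gamma_f\le2/k$ and Lemma 5. For some absolute constant $\beta>0$,
$$Z_f\ge2\beta\,\Gamma_f-\frac C{k^2}\sum_{g\in N(f)}x_g\theta_{g,f}.\tag{14}$$

**Surplus lowers the rate.** Let
$$\Delta=\max_g\,(\beta\Gamma_g-Z_g)^+.$$
We will show that $\Delta=0$. If $Z_g>0$, then (13) gives
$$\varphi_g-a_g=\frac{\varphi_gZ_g}{k_g+Z_g}\ge\frac14\min\Big\{1,\frac{Z_g}{k_g}\Big\}.$$
We also have $\beta\Gamma_g\le Z_g+\Delta$ and $\Gamma_g\le3k_g$. Whatever the sign of $Z_g$, it follows that
$$\Gamma_g\le C\big(k_g(\varphi_g-a_g)+\Delta\big).\tag{15}$$

**Paying for the error.** We claim that for every $f$ of size $k$ and every $g\in N(f)$,
$$\theta_{g,f}\le C\,(k\,y_{g,f}+R_f+\Delta).\tag{16}$$
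This is immediate if $y_{g,f}\ge1/8$. Otherwise $\bar b_{g,f}<1/4$ and $a_g>3/8$, and we proceed in three steps.

*Step 1: $g$ is not much larger than $f$.* With probability at least $e^{-2}$, no edge of $N(f)$ rings before time $1/k$. This event is independent of the run on $E\setminus N(f)$. So $g$ is free at time $1/k$ in the full run with probability at least $\frac34e^{-2}$, and hence $I_g\ge\frac34e^{-2}/k$.

On the other hand, (13) gives $a_gI_g\le\gamma_g\le2/k_g$. Thus $k_g\le Ck$, and (15) yields
$$\Gamma_g\le C(k\,y_{g,f}+\Delta).\tag{17}$$

*Step 2: bounding $o_{g,f}$.* Let $O=N(g)\setminus N(f)$ and $\tau=\min\{1/k,1/k_g\}\ge1/(Ck)$. For $h\in O$, let $p_h$ be the probability that $h$ is free at time $\tau$ in the run on $E\setminus(N(f)\cup N(g))$.

If no edge of $N(f)$ rings before time $\tau$, the run on $E\setminus N(g)$ agrees with this run until then. Hence
$$\bar b_{h,g}\ge e^{-2}(1-p_h).$$
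Next consider the run on $E\setminus N(f)$. Suppose $O$ has exactly one ring before time $\tau$, and that it belongs to $h$. Then $h$ is selected, and blocks $g$, with conditional probability at least $p_h$. These events are disjoint for different $h$, so
$$\bar b_{g,f}\ge e^{-2}\tau\sum_{h\in O}x_ha_hp_h.$$
Split $\varphi_h=(\varphi_h-a_h)+a_h(1-p_h)+a_hp_h$. The two estimates and (17) give
$$\frac{o_{g,f}}2\le\sum_{h\in O}x_h\varphi_h\le e^2\Big(\Gamma_g+\frac{\bar b_{g,f}}\tau\Big)\le C(k\,y_{g,f}+\Delta).\tag{18}$$

*Step 3: bounding $k_g-k$.* Suppose $k_g>k$. Since $n_g\le n_f+o_{g,f}$,
$$1\le k_g-k\le o_{g,f}+X_g-X_f.$$
We apply (9) in three cases.

- If $X_g\ge1.3$, the right side is at most $o_{g,f}+40R_g$.
- If $X_g<1.3$ and $X_f\le0.7$, it is at most $o_{g,f}+26R_f$.
- Otherwise it is at most $o_{g,f}+0.6$. This forces $o_{g,f}\ge0.4$, so it is at most $2.5\,o_{g,f}$.

Since $R_g\le\Gamma_g$, inequalities (17) and (18) prove (16).

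**Conclusion.** Substitute (16) into (14) and use $n_f\le k$:
$$Z_f\ge2\beta\Gamma_f-\frac C{k_0}(\Gamma_f+\Delta).$$
Choose $k_0$ large enough that $C/k_0\le\min\{\beta,1/2\}$. Then $\beta\Gamma_f-Z_f\le\Delta/2$ for every $f$. Hence $\Delta\le\Delta/2$, so $\Delta=0$. It follows that $Z_f\ge\beta\Gamma_f\ge0$ for all $f$. ∎

## A Further Related Work

**Contention resolution.** MacRury, Nuti and Vondrák [MNV26] recently obtained the baseline $(1-e^{-k})/k$ for all $k$-matchoids, a broader class than ours, under a uniformly random order. Our schemes choose their own random order. For ordinary graphs, see [MMG23, NV23].

Several ingredients of our scheme have precedents. The attenuation in Algorithm 1 is due to Lee and Singla [LS18]. Exponential clocks were used for hypergraph matching in [AAZ21]. The idea that an edge benefits when its neighbors are blocked appears in [MMG23] and earlier work on graphs, and [MMZ24] also improve on the baseline through a finer study of an edge's neighborhood. The instance in Proposition 1 is the classical integrality-gap example with repeated lines.

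**The Füredi–Kahn–Seymour conjecture.** The original paper [FKS93] proves the conjecture for uniform hypergraphs, for intersecting hypergraphs, and for constant weights. Bansal and Harris [BH23] prove it for edges of size at most three.

For general hypergraphs, earlier results replace $\rho(|e|)$ by a larger quantity:

- $|e|/(1-\exp(-|e|))$ in [BSSX20];
- $|e|-(|e|-1)x_e$ in [AAZ21];
- $|e|-|e|/(|e|^2+|e|-1)$ in [BH23].

In the worst case each of these is $|e|-o(1)$ or larger as $|e|$ grows, whereas Corollary 1 reaches the conjectured value. Lemma 2 can be viewed as a weighted form of the observation in [dBE48] that compares the lines through a point with the points of a line that misses it.
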